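\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Har}{\mathrm{Har}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\mc}[1]{\mathcal{#1}}

\numberwithin{equation}{subsubsection}
\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[subsubsection]{Remark}

\title[Chow motives for Hilbert modular forms]{Chow motives for Hilbert modular forms over quadratic, cubic, and quartic fields}
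\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach a Chow motive to every Hilbert newform of paritious cohomological weight that is defined over a totally real field of degree $2$, $3$, or $4$ and occurs on a Shimura curve. Over cubic fields the last condition is automatic. The main step is to show that every Hecke correspondence on the associated Kuga varieties satisfies a polynomial equation modulo rational equivalence. We deduce this from a relation among Noether--Lefschetz cycles on powers of the universal elliptic K3 surface, using the recently established algebraicity of the Kuga--Satake correspondence.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a totally real field $F$ of degree $d$. For $F=\Q$, Scholl \cite{Scholl} constructed a Chow motive for the full space of cusp forms of a given weight and level (see also \cite{Wildeshaus}), and then used Hecke operators to cut out the motive of a single newform. The second step takes place modulo homological equivalence, because the identities that make a Hecke operator idempotent are identities in cohomology. The motives of Hilbert modular forms constructed in \cite{BR, Saito} are likewise cut out in cohomology. It is a basic prediction of the Bloch--Beilinson conjectures that all of these come from Chow motives. On a Shimura curve this is clear in parallel weight two, where one can work with the Jacobian.

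In this work, we construct such Chow motives in higher weight for $2\leq d\leq 4$. The closest earlier work that we know is that of Du \cite{Du} on Heegner cycles on the classical Kuga--Sato varieties, in which polynomial relations for Hecke correspondences and numerically trivial correspondences in the fibers also appear. We do not treat $F=\Q$ here.

\subsection{Chow motives}
A weight $(k_\sigma)_{\sigma:F\to\mathbb{R}}$ is \emph{paritious} if all the $k_\sigma$ have the same parity.

\begin{maintheorem}\label{main.motive}
Suppose $2\leq d\leq 4$. Let $f$ be a cuspidal Hilbert newform over $F$ of arbitrary level and character and of paritious weight, with all $k_\sigma\geq 2$. If $d$ is even, assume that $f$ is essentially square integrable at some finite place. Then there is a Chow motive $M(f)$ over $F$, with coefficients in a number field, whose $\lambda$-adic realizations are the two-dimensional Galois representations attached to $f$.
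\end{maintheorem}

Here the Galois representations are normalized as they occur in the cohomology of Shimura curves in \cite{Carayol}.

\subsection{Hecke correspondences modulo rational equivalence}
Let $B/F$ be a quaternion algebra split at exactly one real place, and let $Y/F$ be an associated Shimura curve of sufficiently small level. It carries an abelian scheme $\mc{M}$ of Mumford type (see \S\ref{ss.kuga}). For $n\geq0$, let $W=\mc{M}^n$ be the $n$-fold fiber power, a smooth projective variety. A \emph{Hecke curve} in $Y\times Y$ is the image of a geometric component of a Hecke correspondence. We write
\[ \mc{A}(W)\subseteq \CH^{\dim W}(W_{\Qb}\times W_{\Qb})\otimes\Qb \]
for the span of the subvarieties lying over Hecke curves. It is a subalgebra for composition, and it contains the Hecke operators and the relative self-correspondences of $W/Y$ of degree zero.

\begin{maintheorem}\label{main.algebraic}
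Suppose $2\leq d\leq4$. Every element of $\mc{A}(W)$ is a root of a non-zero polynomial with coefficients in $\Qb$.
\end{maintheorem}

Since Chow correspondences act on motivic cohomology, we obtain:

\begin{maincorollary}\label{main.eigen}
Let $T\in\mc{A}(W)$. Over any extension field of $\Qb$, the Chow groups and motivic cohomology groups of $W$ with $\Qb$-coefficients are direct sums of generalized eigenspaces for $T$. The eigenvalues lie in a finite set depending only on $T$.
\end{maincorollary}

\subsubsection{}
The proof of Theorem \ref{main.algebraic} has three steps. First, a section of an elliptic K3 surface is a triple of polynomials satisfying the Weierstrass equation. Requiring it to pass through $r$ given points leads to an Euler class, and for $3m<r\leq 9m-5$ this expresses the cycle of sections of height $2m$ in terms of sections of smaller height. Polynomial triples with common zeros are the quasimaps of Witten and Givental \cite{Witten, Givental}, but we never need to compute the contribution of the common zeros.

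Second, $Y\times Y$ carries a variation of Hodge structure of K3 type and rank $4d$, whose Noether--Lefschetz divisors are the Hecke curves. After adding a definite lattice, as in the embedding trick of \cite{Borcherds, YZZ}, we can pull back the relation.

Third, the resulting relations see only the trace to $\Q$ of the degree of a Hecke correspondence, and there are many totally positive elements with a given trace. We separate them by varying the trace form until the Newton polyhedron of a formal Hilbert $q$-expansion has a small face. This gives a bound on orders of vanishing, which plays the same role as the slope bound in \cite{BWR}.

\begin{remark}
To pass from K3 surfaces to abelian varieties we use the algebraicity of the Kuga--Satake correspondence, proved in the recent preprint \cite{OpenAI}. It is stated as Theorem \ref{thm.KS} and enters only through Lemma \ref{lem.hodge}.
\end{remark}

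\begin{remark}
One expects these results for every $d$. Our restriction comes from the rank of the K3 lattice: we need $20-4d\geq4$. One also expects every homologically trivial element of $\mc{A}(W)$ to be nilpotent, so that the eigenvalues in Corollary \ref{main.eigen} all occur in cohomology. We do not prove this.
\end{remark}

\subsection{Outline}
In \S\ref{s.prelim} we fix notation and recall the results we use. In \S\ref{s.K3} we prove the relation on elliptic K3 surfaces, and in \S\ref{s.transfer} we transfer it to Kuga varieties. In \S\ref{s.finite} we deduce a finiteness statement at the generic point of $Y$. In \S\ref{s.proofs} we prove Theorems \ref{main.algebraic} and \ref{main.motive}.

\section{Preliminaries and notation}\label{s.prelim}

From now on $2\leq d\leq4$. Chow groups have coefficients in $\Qb$, and thus inject under extension of the base field. An element of a $\Qb$-algebra is \emph{integral} if it is a root of a non-zero polynomial.

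\subsection{Cycles}

\subsubsection{Nilpotence}\label{sss.kimura}
Let $M$ be a finite sum of Tate twists of Chow motives of complex abelian varieties. The homologically trivial elements of $\End(M)$ form a nilpotent ideal (\cite{Kimura}, \cite[Proposition 9.1.14]{AK}). By Cayley--Hamilton, every element of $\End(M)$ is therefore integral. If $uv$ is integral then so is $vu$. Thus an endomorphism of any Chow motive that factors through such an $M$ is integral.

\subsubsection{Spreading out}\label{sss.spread}
Consider a smooth projective family over a smooth complex curve, and a flat cohomology class that is algebraic on the very general fiber. Then there is a cycle on the total space inducing this class on every fiber. Indeed, countability of Hilbert schemes gives such a cycle over a finite cover of an open subset, and we take its closure and its normalized trace.

\subsubsection{Harmonic polynomials}\label{sss.harmonic}
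On a quadratic space with form $Q$, every polynomial is uniquely a sum of terms $Q^aP$ with $P$ homogeneous and harmonic. This decomposition commutes with the orthogonal group. For the product of a harmonic polynomial of degree $a$ with a polynomial of degree at most $b$, the harmonic components have degrees in $[a-b,a+b]$. This follows by induction from the case of a linear form.

\subsection{Kuga varieties}\label{ss.kuga}
We write $\nu$ for the reduced norm of $B$. We write $B^1$ for the group of elements of norm $1$, also viewed as an algebraic group over $\Q$, and $B^+$ for the group of elements of totally positive norm. Through the split real place, $B^+$ acts on the upper half plane $\mathfrak{H}$, and $\tau\in\mathfrak{H}$ determines $h_\tau:\C^\times\to(B\otimes\mathbb{R})^\times$.

\subsubsection{}
Let $D$ be the corestriction of $B$ to $\Q$. Thus $D\otimes\Qb=\bigotimes_\sigma B_\sigma$ with $B_\sigma\cong M_2(\Qb)$, and $g\in B$ acts on $D$ by left multiplication by $\bigotimes_\sigma g_\sigma$. Each $h_\tau$ defines a Hodge structure of type $\{(-1,0),(0,-1)\}$ on $D$. These admit a $B^1$-invariant polarization, since one exists over $\mathbb{R}$ and positivity is an open condition. We obtain a morphism from the Shimura datum of $B^\times$ to a Siegel datum (cf.\ \cite[\S4]{Mumford}). By functoriality of canonical models, this gives the abelian scheme $\mc{M}\to Y$ and its Hecke correspondences over $F$.

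\subsubsection{}\label{sss.connected}
Fix a maximal order $\mc{O}\subseteq B$. For a small principal congruence subgroup $\Gamma\subseteq\mc{O}\cap B^1$, the same construction gives $W_\Gamma\to Y_\Gamma=\Gamma\backslash\mathfrak{H}$, defined over $\Qb$. We write $W_\tau$ for the fiber at $\tau\in\mathfrak{H}$. Its homology with $\Qb$-coefficients is identified with a fixed graded space $H$. Put $\mc{E}=\bigoplus_i\End(H_i)$. The action on $D$ induces a multiplicative polynomial map $\rho:B\to\mc{E}$. For $g\in B^+$, $\rho(g)$ is induced by a quasi-isogeny $W_\tau\to W_{g\tau}$. We write $\mc{R}\subseteq\mc{E}$ for the commutant of $\rho(B^1)$.

\subsection{Elliptic K3 surfaces}\label{ss.K3}
We recall some standard facts; see \cite{Huybrechts, Miranda}. Let $S$ be the open set of pairs $(a,b)$ of complex binary forms of degrees $8$ and $12$ for which
\[ y^2z=x^3+axz^2+bz^3 \]
defines a smooth surface over $\PP^1$. Let $X\to S$ be the resulting family of K3 surfaces, $O$ its zero section, and $\iota$ the involution $y\mapsto-y$.

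\subsubsection{}\label{sss.sections}
On each surface, $\iota$ acts by $-1$ on the orthogonal complement $\Lambda\subseteq H^2$ of $O$ and the fiber class. For $Q(\beta)=-\beta^2/2$, this is an even unimodular lattice of signature $(18,2)$. All fibers over $\PP^1$ are irreducible, so projection to $\Lambda$ identifies the sections with the Hodge classes in $\Lambda$. A section $P\neq O$ has $Q(P)=P\cdot O+2$.

\subsubsection{}\label{sss.moduli}
The local period maps on $S$ are submersions. The stack $[S/(\SL_2\times\mathbb{G}_m)]$ is a separated Deligne--Mumford stack. By the Torelli theorem and the surjectivity of the period map, its coarse space is $O^+(\Lambda)\backslash\mathbb{D}^\circ$. Here $\mathbb{D}^\circ$ is the complement, in the period domain, of the hyperplanes orthogonal to the \emph{roots}, i.e.\ the vectors with $Q=1$. The $\mathbb{G}_m$-torsor on the stack is that of the Hodge bundle $H^{2,0}$, which is therefore trivial on $S$.

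\subsubsection{}\label{sss.NL}
For $m\geq2$, let $j_m:Z_m\to S$ be the part of the relative Picard scheme parameterizing primitive $\beta\in\Lambda$ with $Q(\beta)=m$. It is finite over $S$, and locally it is the smooth hypersurface on which the period of $\beta$ vanishes. Its normal bundle is dual to the Hodge bundle, and so is trivial. Primitive vectors of a given norm form a single $O^+(\Lambda)$-orbit, so $j_m(Z_m)$ is irreducible. The fiber over a very general point of $j_m(Z_m)$ is $\{\pm\beta\}$. Thus $\beta\mapsto-\beta$ acts transitively on the components of $Z_m$.

\subsubsection{}
Finally, we state the result of \cite{OpenAI}.

\begin{theorem}\label{thm.KS}
Let $X_0$ be a complex projective K3 surface, $T$ its rational transcendental cohomology, and $A_0$ the Kuga--Satake variety of $T$. The Kuga--Satake embedding $T\hookrightarrow H^1(A_0)\otimes H^1(A_0)$ is induced by a rational algebraic cycle on $X_0\times A_0\times A_0$.
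\end{theorem}

\section{A relation on powers of the universal elliptic K3 surface}\label{s.K3}

In this section we construct the rational equivalence from which all of our results follow. We write $X^r$ for the fiber power over $S$. For a point $(u_1,\dots,u_r)$ of $X^r$, we write $p_i\in\PP^1$ for the image of $u_i$.

\subsection{The harmonic projector}
Let $\Pi$ be the projector on $X^r$ for the character of $\{\pm1\}^r\rtimes\mathfrak{S}_r$ that is $-1$ on each involution $\iota_i$ and trivial on $\mathfrak{S}_r$. It cuts out $\Sym^r\mathfrak{v}$, where $\mathfrak{v}$ is the weight zero twist of the relative Chow motive $(X,(1-\iota)/2)$.

The motive $\mathfrak{v}$ is symmetrically self-dual of dimension $20$. Multiplication $q$ by the class of the diagonal and the contraction $\partial$ therefore satisfy the usual $\mathfrak{sl}_2$-relations on $\bigoplus_r\Sym^r\mathfrak{v}$. The classical formula for harmonic projection is a formal consequence of these relations. It gives a relative Chow correspondence
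\[ \Har=\Big(1+\sum_{i\geq1}\gamma_{r,i}\,q^i\partial^i\Big)\Pi,\qquad\gamma_{r,i}\in\Q, \]
with $\Har\circ q=0$.

\begin{lemma}\label{lem.collision}
$\Har$ kills every class in $\CH(X^r)$ supported on $\bigcup_{i\neq j}\{p_i=p_j\}$.
\end{lemma}

\begin{proof}
It suffices to treat $\{p_1=p_2\}$. This is $E\times_TE$, where $E$ is the Weierstrass curve over $T=\PP^1\times X^{r-2}$. Let $\Pi_2$ be the analog of $\Pi$ for the first two factors. It acts on $\CH(E\times_TE)$, and $\Pi\Pi_2=\Pi$.

We first compute $\Pi_2\CH(E_\eta\times E_\eta)$ for a geometric point $\eta$ of $T$. If $E_\eta$ is singular, every class comes from the normalization $\PP^1\times\PP^1$. There $\iota_1$ acts trivially on Chow groups, so the result is zero. If $E_\eta$ is smooth, the result is spanned by $\Pi_2\Delta$, where $\Delta$ is the diagonal. Indeed, the fundamental class is killed, and in codimension one we get the Rosati-symmetric endomorphisms, which are scalars. Symmetric zero-cycles are determined by their degree and sum, because $\Sym^2E_\eta$ is a $\PP^1$-bundle over $E_\eta$, and both invariants vanish on the image of $\Pi_2$.

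By Noetherian induction on supports in $T$, every element of $\Pi_2\CH(E\times_TE)$ is $\Pi_2\Delta_*\delta_E$, where $\delta_E$ is the pullback to $E$ of some $\delta\in\CH(T)$. The same induction shows that $\Pi_2$ kills all classes supported over the discriminant $4a^3+27b^2=0$.

Write $\delta=\delta_0+h\delta_1$, with $\delta_i\in\CH(X^{r-2})$ and $h$ the class of a point of $\PP^1$. The discriminant has class $24h$, so $h\delta_1$ contributes zero. The contribution of $\delta_0$ is the product of $\delta_0$ with the diagonal of $X$, which $\Pi$ sends into the image of $q$.
\end{proof}

\subsection{The relation}

\begin{proposition}\label{prop.K3}
Let $m\geq2$ and let $r$ be even with $3m<r\leq9m-5$. There are constants $c_2,\dots,c_m$ with $c_m\neq0$, and classes $\alpha_k\in\CH^r(X^r\times_SZ_k)$, such that
\[ \sum_{k=2}^m j_{k*}\alpha_k=0\quad\text{in }\CH^{r+1}(X^r), \]
and such that $\alpha_k$ has cohomology class $c_k\Har(\beta^{\otimes r})$ on the fiber over each $\beta\in Z_k$.
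\end{proposition}

\begin{proof}
Put $e=3m$ and $\mc{V}=\mc{O}_{\PP^1}(e-2)\oplus\mc{O}_{\PP^1}(e)\oplus\mc{O}_{\PP^1}(e-6)$. The surfaces lie in the bundle of lines in $\mc{V}$, and the Weierstrass equation is a cubic map $\Phi:\mc{V}\to\mc{O}_{\PP^1}(3e-6)$. Let $\PP$ be the projective space of sections $s=(x,y,z)$ of $\mc{V}$. It has dimension $3e-6$. Let $U\subseteq X^r$ be the open set where the $p_i$ are distinct.

On $\PP\times U$, we require that $s(p_i)$ lie on the line $u_i$ for every $i$. This defines the zero scheme $I_1$ of a section of a vector bundle of rank $2r$. On $I_1$ the form $\Phi(s)$ vanishes at each $p_i$. Thus it is a section of $\mc{O}_{\PP}(3)\otimes\mc{W}$, where $\mc{W}$ is the bundle on $U$ of binary forms of degree $3e-6$ vanishing at all the $p_i$. Since $r\leq3e-5$, the rank of $\mc{W}$ is $3e-5-r$. Let $I\subseteq I_1$ be the zero scheme of this second section. Taking the two localized top Chern classes \cite[\S14.1]{Fulton} gives
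\[ \xi\in\CH_{\dim S+r-1}(I). \]
Its image in $\CH(\PP\times U)$ is a product of Chern classes of bundles preserved by $\iota_1$. Hence $\Pi$ kills the pushforward of $\xi$ to $U$.

At a point of $I$, removing the common zeros of $x,y,z$ gives a section $P$ of the surface. For each $i$, either $u_i\in P$ or $p_i$ is a common zero. If $P\neq O$ and there are $e'$ common zeros, counted with multiplicity, then $e=3Q(P)+e'$. This follows from \S\ref{sss.sections}, because $z=0$ cuts out $3O$. There are three cases.

\begin{enumerate}
\item $P=O$. There are at most $e<r$ common zeros, so some $u_i$ lies on $O$. The locus $\{u_i\in O\}$ is fixed pointwise by $\iota_i$, so $\Pi$ kills all cycles supported on it.
\item $P\neq O$, and either $e'>0$ or $P$ is not primitive. Then the point lies over $j_k(Z_k)$ for some $k<m$.
\item $e'=0$ and $P$ is primitive. These points form an open subset of $I$, in bijection with the points of $Z_m\times(\PP^1)^r$ with distinct $p_i$. It has the expected dimension, so on it $\xi$ is a combination of all the components with positive coefficients.
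\end{enumerate}

We push a representative of $\xi$ forward to $U$, take its closure in $X^r$, and apply $\Har$. By the localization sequence and Lemma \ref{lem.collision}, the result is zero. Lifting the cycles in cases (2) and (3) along the finite maps $j_k$, we obtain a relation $\sum j_{k*}\alpha_k=0$ with each $\alpha_k$ in the image of $\Har$. On each component of $Z_m$, the class $\alpha_m$ is a positive multiple of $\Har(P^r)$.

On a component of $Z_k$, the fiberwise class of $\alpha_k$ is a flat harmonic tensor that is Hodge at every point. The periods fill an open subset of the period domain of $\beta^\perp$, so this tensor is invariant under $\mathrm{SO}(\beta^\perp)$. The symmetric invariants of this group are the polynomials in $\beta$ and $q$. Hence the tensor is a constant multiple of $\Har(\beta^{\otimes r})$.

Finally, we average $\alpha_k$ under $\beta\mapsto-\beta$, which does not change $j_{k*}\alpha_k$. By \S\ref{sss.NL}, the constant is now the same on all components. Since $r$ is even, it is positive for $k=m$.
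\end{proof}

\section{Transfer to Kuga varieties}\label{s.transfer}

In this section we turn Proposition \ref{prop.K3} into relations among Hecke translates of a fiber. In this section and the next, $W=W_\Gamma$ and $Y=Y_\Gamma$ as in \S\ref{sss.connected}.

\subsection{K3 surfaces attached to pairs of points}

\subsubsection{}\label{sss.K}
For $t\in F$ totally positive, $Q_t(g)=\tr_{F/\Q}(t\nu(g))$ is a quadratic form of signature $(4d-2,2)$ on the $\Q$-vector space $B$. Since $20-4d\geq3$, Hasse--Minkowski gives a positive definite space $(K,Q_K)$ of dimension $20-4d$ such that $(B,Q_1)\oplus K$ contains an even unimodular lattice $\Lambda_0$. We fix $K$ and $\Lambda_0$. If $B$ splits at all places above a prime $\ell$, then $B_\ell$ and $\Lambda_0\otimes\Q_\ell$ are hyperbolic, so $K_\ell$ is hyperbolic.

A lattice $\Lambda\subseteq B\oplus K$ is \emph{$t$-admissible} if it is even unimodular for $Q=Q_t+Q_K$ and $\Lambda\cap K$ contains no root.

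\subsubsection{}
For $\tau,\tau'\in\mathfrak{H}$, let $V_{\tau,\tau'}$ be $B$ with the Hodge structure $g\mapsto h_{\tau'}(z)gh_\tau(z)^{-1}$. It is of K3 type and is polarized by $Q_t$. A non-zero $g$ is a Hodge class if and only if $g\in B^+$ and $\tau'=g\tau$, and its period then has a simple zero as a function of $\tau'$. We give $K$ the trivial Hodge structure.

\begin{lemma}\label{lem.hodge}
Suppose $\tau'\notin B^+\tau$, and let $X_0$ be a projective K3 surface whose transcendental cohomology is $(V_{\tau,\tau'},Q_t)$.
\begin{enumerate}
\item Every $B^1\times B^1$-equivariant linear map from $V_{\tau,\tau'}^{\otimes a}$ to $\mathrm{Hom}(H_i(W_\tau),H_i(W_{\tau'}))$ is induced by a cycle on $X_0^a\times W_\tau\times W_{\tau'}$.
\item Every element of $\mc{R}$ is induced by a cycle on $W_\tau\times W_\tau$.
\end{enumerate}
\end{lemma}

Such an $X_0$ exists for $t=1$ by \S\ref{sss.K}, so (2) holds for every $\tau$. The argument below is in the spirit of \cite{vanGeemen, Schlickewei}.

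\begin{proof}
Write $V=V_{\tau,\tau'}$ and let $C$ be its Clifford algebra. It is the first homology of an abelian variety $A$ isogenous to the square of the Kuga--Satake variety. By Theorem \ref{thm.KS}, left multiplication $V\to\End(C)$ is algebraic. It has an algebraic left inverse: its composition with its adjoint for a polarization is an automorphism of $V$, whose inverse is algebraic by Cayley--Hamilton.

The homological motives generated by $A$ form a semisimple Tannakian category \cite{Lieberman, Jannsen}. Let $G\subseteq\mathrm{GL}(C)$ be its group, so that the $G$-invariant tensors are algebraic. The group $G$ commutes with right multiplications and with the parity grading, and it preserves $V\subseteq\End(C)$. Hence $G\subseteq\mathrm{GSpin}(V)$.

Over $\Qb$ we have $V=\bigoplus B_\sigma$ and $B^1\times B^1=\prod\mathrm{Spin}(B_\sigma)$. Let $z_\sigma\in C\otimes\Qb$ be the product of an orthogonal basis of $B_\sigma$. It commutes with $B^1\times B^1$, whose real points contain the Hodge circle. So left multiplication by $z_\sigma$ lies in $\End(A)\otimes\Qb$, and $G$ commutes with it. This means that $G$ preserves each $B_\sigma$ and acts on it with determinant one. Thus $G$ lies in the group generated by the scalars and $B^1\times B^1$.

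As a representation of $B^1\times B^1$, the space $C\otimes\Qb$ is a multiple of $\bigotimes_\sigma(S_\sigma\oplus S'_\sigma)$, where $S_\sigma$ and $S'_\sigma$ are the standard representations of the two factors. It contains $\bigotimes S_\sigma$ and $\bigotimes S'_\sigma$, so $W_\tau$ and $W_{\tau'}$ are isogeny factors of a power of $A$. The tensors in (1) and (2) have weight zero and are fixed by $B^1\times B^1$. They are therefore fixed by $G$.
\end{proof}

\subsection{Cycles over a Hecke orbit}

\subsubsection{}\label{sss.negligible}
Fix $\tau\in\mathfrak{H}$ whose image in $Y(\C)$ is transcendental, i.e.\ does not lie in $Y(\Qb)$. The images of the $g\tau$, $g\in B^+$, are the \emph{Hecke points}. Let $\mc{N}_\tau\subseteq\CH^{\dim W}(W_\tau\times W_\C)$ be spanned by the pushforwards of
\begin{enumerate}
\item[(a)] homologically trivial cycles on $W_\tau\times W_y$, for $y$ a Hecke point, and
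\item[(b)] arbitrary cycles on $W_\tau\times W_y$, for $y\in Y(\Qb)$.
\end{enumerate}
Let $\mc{C}$ be the quotient by $\mc{N}_\tau$. The classes supported over any one Hecke point span a finite-dimensional subspace of $\mc{C}$.

Let $g\in B^+$ and $x\in\rho(g)\mc{R}$. By Lemma \ref{lem.hodge}(2), $x$ is the class of a cycle on $W_\tau\times W_{g\tau}$. This cycle defines an element $[g,x]\in\mc{C}$ depending only on $g$ and $x$.

\subsubsection{}
A polynomial map $P:(B\oplus K)\otimes\Qb\to\mc{E}$ is \emph{equivariant} if
\[ P(b_1gb_2,\kappa)=\rho(b_1)P(g,\kappa)\rho(b_2)\quad\text{for }b_1,b_2\in B^1. \]
In this case $P(g,\kappa)\in\rho(g)\mc{R}$ for $g\in B^+$. Given a $t$-admissible $\Lambda$, choose $\Gamma'\subseteq\Gamma$ of finite index preserving $\Lambda$ under left multiplication on $B$. We put
\[ z_m(\Lambda,P)=\frac{1}{[\Gamma:\Gamma']}\sum_{\substack{(g,\kappa)\in\Gamma'\backslash\Lambda\\ g\in B^+,\ Q(g,\kappa)=m}}[g,P(g,\kappa)]\in\mc{C}. \]
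The sum is finite and independent of $\Gamma'$. For $P$ homogeneous of odd degree it is zero, since opposite vectors cancel. We call the finitely many Hecke points that occur for $m=1$ the \emph{exceptional points} of $\Lambda$.

\begin{proposition}\label{prop.transfer}
Let $m\geq2$ and let $r$ be even with $3m<r\leq9m-5$. There are constants $c'_k$, depending only on $m$ and $r$, with the following property. For every $t$-admissible $\Lambda$, and every equivariant $P$ that is homogeneous of degree $r$ and harmonic for $Q_t+Q_K$,
\[ z_m(\Lambda,P)=\sum_{k<m}c'_k\,z_k(\Lambda,P) \]
modulo classes supported over the exceptional points of $\Lambda$.
\end{proposition}

\begin{proof}
As $\tau'$ varies, $V_{\tau,\tau'}\oplus K$ defines a variation of Hodge structure on $Y'=\Gamma'\backslash\mathfrak{H}$ with lattice $\Lambda$. The square of its Hodge bundle is the canonical bundle. Remove from $Y$ the exceptional points and the support of a non-zero canonical divisor defined over $\Qb$, and let $Y^\circ\subseteq Y'$ be the preimage of what remains.

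Since $\Lambda\cap K$ has no roots, the period map sends $Y^\circ$ to $O^+(\Lambda)\backslash\mathbb{D}^\circ$. By \S\ref{sss.moduli}, on some finite cover $\tilde Y\to Y^\circ$ the variation comes from a map to $[S/(\SL_2\times\mathbb{G}_m)]$. After a further cover the Hodge bundle is trivial, and $\SL_2$-torsors on a smooth affine curve are trivial. We thus obtain a map $\tilde Y\to S$.

We pull back the relation of Proposition \ref{prop.K3} along this map. The scheme $\tilde Y\times_SZ_k$ has two kinds of connected components. Those for $\beta\in\Lambda\cap K$ are \'etale over $\tilde Y$. They contribute zero by the excess intersection formula, because the normal bundle of $Z_k$ is trivial. Those for $\beta=(g,\kappa)$ with $g\neq0$ are finite and lie over $g\tau$, with length equal to the ramification index of $\tilde Y\to Y^\circ$. Each contributes this length times the restriction of $\alpha_k$ to the fiber.

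The polarization of $P$ is a flat linear map $\Sym^r(V_{\tau,\tau'}\oplus K)\to\mc{E}$. As $P$ is harmonic, it sends $\Har(\beta^{\otimes r})$ to $P(\beta)$. It is algebraic on the very general fiber, by Lemma \ref{lem.hodge}(1) and because $K$ is spanned by divisors. By \S\ref{sss.spread} it is induced by a relative correspondence from $X^r_{\tilde Y}$ to $W_\tau\times W_{\tilde Y}$. Applying this correspondence and pushing forward, we find
\[ \sum_{k=2}^mc_k\,z^{\mathrm{prim}}_k(\Lambda,P)=0 \]
in $\mc{C}$, modulo classes over the exceptional points. Here the superscript restricts the sum to primitive vectors. We conclude by inverting the triangular system $z_k=\sum_{u^2\mid k}u^rz^{\mathrm{prim}}_{k/u^2}$.
\end{proof}

\section{Finiteness at the generic point}\label{s.finite}

In this section we show that restriction from $W\times W$ to $W_\tau\times W$ maps $\mc{A}(W)$ onto a finite-dimensional subspace of $\mc{C}$.

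\subsection{Fourier coefficients of a functional}\label{ss.fourier}
The invariants of $B^1\times B^1$ on $B\otimes\Qb$ are the polynomials in the $\nu(g_\sigma)$. By Hilbert's finiteness theorem, the equivariant polynomial maps $B\otimes\Qb\to\mc{E}$ form a finitely generated module over this ring. Fix finitely many generators $\Psi_i$, each homogeneous in every $g_\sigma$. Every equivariant $P$ can then be written as
\[ P(g,\kappa)=\sum_iR_i(\nu(g),\kappa)\Psi_i(g) \]
with scalar polynomials $R_i$.

Let $\theta:\mc{C}\to\Qb$ be a linear functional. For $g\in B^+$, let $\lambda_i(g)$ be the average of $\theta[g',\Psi_i(g')]$ over $g'\in\Gamma\backslash\Gamma g\Gamma$. The function $\lambda_i$ is $\Gamma$-bi-invariant, and it transforms by a character under $F^\times$.

An element of $\mc{A}(W)$ is a sum of relative correspondences over curves parameterized by $\tau'\mapsto(\tau',g\tau')$. The fiberwise class of each is flat, so it lies in $\rho(g)\mc{R}$ by Zariski density of the monodromy. For $x\in\mc{R}$ the map $g\mapsto\rho(g)x$ is equivariant. It follows that $\theta$ kills the image of $\mc{A}(W)$ if all the $\lambda_i$ vanish.

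For a coset $\Omega$ of a lattice in $B$ and for $\xi\in F$ totally positive, we put
\[ a_i(\Omega,\xi)=\frac{1}{[\Gamma:\Gamma']}\sum_{g\in\Gamma'\backslash\Omega,\ \nu(g)=\xi}\lambda_i(g), \]
where $\Gamma'\subseteq\Gamma$ is any subgroup of finite index preserving $\Omega$. The \emph{slices} of a lattice $\Lambda\subseteq B\oplus K$ are the finitely many non-empty sets $\Lambda[\kappa]=\{g:(g,\kappa)\in\Lambda\}$.

A $t$-admissible $\Lambda$ has finitely many translates under right multiplication by $\Gamma$, and they are all $t$-admissible. The average of $\theta(z_m(-,P))$ over these translates is
\begin{equation}\label{eq.average}
\zeta_m(\Lambda,P)=\sum_{\tr(t\xi)+Q_K(\kappa)=m}\ \sum_iR_i(\xi,\kappa)\,a_i(\Lambda[\kappa],\xi).
\end{equation}
It depends only on the restriction of $P$ to the quadric $Q=m$.

\subsection{A finite family of lattices}
Fix a finite set $\Sigma$ of rational primes containing $2$, the primes ramified in $F$, and the primes below the discriminant of $B$ and the level of $\Gamma$. We take it large enough that the ring of $\Sigma$-integers of $F$ is principal and that $\Lambda_{0,\ell}=\mc{O}_\ell\oplus(\Lambda_0\cap K)_\ell$ for $\ell\notin\Sigma$.

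\begin{lemma}\label{lem.family}
There is a finite set $\mc{L}$ of $1$-admissible lattices, all equal to $\Lambda_0$ away from $\Sigma$, with the following property. If $a_i(\Omega,\xi)=0$ for all $\xi$ and all slices $\Omega$ of members of $\mc{L}$, then $\lambda_i=0$. The set $\mc{L}$ does not depend on $\theta$.
\end{lemma}

\begin{proof}
Let $\mc{B}=\prod_{v\mid\Sigma}(B_v\setminus\{0\})$. Let $\Gamma_\Sigma$ be the closure of $\Gamma$ in $\prod_{v\mid\Sigma}B^1_v$, and let $\mc{U}\subseteq F^\times$ be the group of $\Sigma$-units. Call a subset of $\mc{B}$ \emph{small} if any two of its elements with the same reduced norm lie in one $\Gamma_\Sigma\times\Gamma_\Sigma$-orbit. On $\mc{B}$ the norm is a submersion, and the tangent spaces of the orbits are those of its fibers. So every point has a small neighborhood, by the implicit function theorem.

Let $g\in\mc{B}$, with components $g_\ell\in B_\ell$. We claim that some $\mc{U}$-multiple of $g$ lies in the closure of a slice of a $1$-admissible lattice, equal to $\Lambda_0$ away from $\Sigma$, and that this closure can be taken small.

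If $K_\ell$ is anisotropic, then $B_v$ is a division algebra for some $v\mid\ell$ by \S\ref{sss.K}, so $\nu(g_\ell)\neq0$. By Dirichlet's unit theorem, $\mc{U}$ is Zariski dense in $\mathrm{Res}_{F/\Q}\mathbb{G}_m$. After scaling $g$, we may thus assume $Q_1(g_\ell)\neq0$ for all such $\ell$. Since $\dim K\geq4$, for every $\ell\in\Sigma$ there is now a non-zero $\kappa_\ell\in K_\ell$ such that $x_\ell=(g_\ell,\kappa_\ell)$ is isotropic.

Let $N$ be a high power of $\prod_{\ell\in\Sigma}\ell$. Write $\Lambda_{0,\ell}=\langle e_1,e_2\rangle\perp\Lambda'_\ell$, where $e_1,e_2$ is a hyperbolic pair and $x_\ell/N=ce_1$. Define a global even unimodular lattice $\Lambda$ by
\[ \Lambda_\ell=\langle ce_1,c^{-1}e_2\rangle\perp\Lambda'_\ell\subseteq\Q_\ell x_\ell+\Lambda_{0,\ell}\quad(\ell\in\Sigma),\qquad\Lambda_\ell=\Lambda_{0,\ell}\quad(\ell\notin\Sigma). \]
Both components of $x_\ell$ are non-zero. Hence $\Lambda_\ell\cap B_\ell$ and $\Lambda_\ell\cap K_\ell$ lie in compact sets that are independent of $N$ and that can be kept fixed when $\kappa_\ell$ is moved slightly on its quadric.

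In particular, the roots of $\Lambda\cap K$ lie in a fixed finite set. We move $\kappa_2$ so that it is orthogonal to no element of this set. Every element of $\Lambda\cap K$ pairs with $\kappa_2$ into $N\Z_2$, so for large $N$ there are no roots. Moreover, $g/N+\prod_{\ell\in\Sigma}(\Lambda_\ell\cap B_\ell)$ is the closure of a slice. It is small for large $N$, because its multiple by $N$ shrinks to $g$. This proves the claim.

Since $\mc{B}/\mc{U}$ is quasi-compact, the $\mc{U}$-translates of finitely many of these small open sets cover $\mc{B}$. Let $\mc{L}$ be the corresponding set of lattices.

Suppose now that all the $a_i(\Omega,\xi)$ vanish, and let $g\in B^+$. After scaling by $F^\times$, we may assume that $g$ is a primitive element of $\mc{O}_v=M_2(\mc{O}_{F,v})$ for all $v\nmid\Sigma$, and that it lies in one of the chosen slices $\Omega$. We show $\lambda_i(g)=0$ by induction on the prime-to-$\Sigma$ part of $N_{F/\Q}\nu(g)$. Let $g'\in\Omega$ with $\nu(g')=\nu(g)$. If $g'$ is primitive at all $v\nmid\Sigma$, it lies in the double coset of $g$ at every finite place, and so in $\Gamma g\Gamma$ by strong approximation. Otherwise $\lambda_i(g')=0$, by rescaling $g'$ and applying the inductive hypothesis. Thus $a_i(\Omega,\nu(g))$ is a positive multiple of $\lambda_i(g)$.
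\end{proof}

We write $\mc{S}(\theta)$ for the set of $\xi$ such that $a_i(\Omega,\xi)\neq0$ for some $i$ and some slice $\Omega$ of a member of $\mc{L}$. It lies in a fractional ideal $\mathfrak{a}$ that is supported on $\Sigma$ and independent of $\theta$. It is non-empty whenever $\theta$ is non-zero on the image of $\mc{A}(W)$.

\subsection{Varying the trace form}
Call $\pi\in\mc{O}_F$ \emph{auxiliary} if it is totally positive, has prime norm $p\notin\Sigma$, and is sufficiently close to $1$ at the places above $\Sigma$. The last condition means that, locally at $\Sigma$, multiplication by $\pi$ preserves each slice of each $\Lambda\in\mc{L}$, and each such $\Lambda$ is even unimodular for $Q_{1/\pi}+Q_K$. By Hecke's theorem on primes in sectors \cite{Hecke}, every non-empty open cone in $\mathbb{R}_{>0}^d$ contains infinitely many auxiliary elements.

\begin{lemma}\label{lem.twist}
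Let $\pi$ be auxiliary. For each $\Lambda\in\mc{L}$ there is a $(1/\pi)$-admissible lattice $\Lambda^\pi$ such that the following hold for every $\theta$.
\begin{enumerate}
\item If $a_i(\Omega',\xi)\neq0$ for a slice $\Omega'$ of $\Lambda^\pi$, then $\xi\in\mc{S}(\theta)\cup\pi^2\mc{S}(\theta)$.
\item If $a_i(\Omega,\xi)\neq0$ for a slice $\Omega$ of $\Lambda$, then $a_i(\Omega',\xi)\neq0$ for some slice $\Omega'$ of $\Lambda^\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
We change $\Lambda$ only at $p$. The completion of $\mc{O}$ at $\pi$ is $M_2(\Z_p)$, with form $\det/\pi$. By \S\ref{sss.K}, $(\Lambda\cap K)_p$ has an orthogonal summand $(M_2(\Z_p),-\det)$. Put $\varpi=\mathrm{diag}(1,\pi)$. We replace the sum of these two summands by
\[ \{(g,k\varpi^{-1}):g,k\in M_2(\Z_p),\ g\equiv k\bmod p\}. \]
The form $(\det g-\det k)/\pi$ is integral on this lattice, and comparing determinants shows that it is unimodular. We have $\Lambda^\pi\cap K\subseteq\Lambda\cap K$, so $\Lambda^\pi$ is $(1/\pi)$-admissible.

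The slices of $\Lambda^\pi$ are the sets $\Omega_k=\{g\in\Omega:g\equiv k\bmod\pi\}$, for $\Omega$ a slice of $\Lambda$ and $k\in M_2(\mathbb{F}_p)$. Since $\sum_ka_i(\Omega_k,\xi)=a_i(\Omega,\xi)$, we get (2).

We have $\Omega_0=\pi\Omega$, so $a_i(\Omega_0,\xi)$ is a multiple of $a_i(\Omega,\xi/\pi^2)$. By strong approximation, the stabilizer of $\Omega$ in $\Gamma\times\Gamma$ surjects onto $\SL_2(\mathbb{F}_p)^2$. This group is transitive on the non-zero matrices of a given determinant. Thus $a_i(\Omega_k,\xi)$ takes the same value for all $k\neq0$ with $\det k\equiv\xi$, and it is zero for the other $k\neq0$. That value is a multiple of $a_i(\Omega,\xi)-a_i(\Omega_0,\xi)$, which gives (1).
\end{proof}

\subsection{Bounding the order of vanishing}

\begin{theorem}\label{thm.finite}
The image of $\mc{A}(W)$ in $\mc{C}$ is finite-dimensional.
\end{theorem}

\begin{proof}
Suppose not, and enumerate the Hecke points. For each $j$ there is a functional $\theta_j$ that kills all classes over the first $j$ Hecke points and is non-zero on the image of $\mc{A}(W)$. For $t\in F\otimes\mathbb{R}=\mathbb{R}^d$ totally positive, put
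\[ \phi_j(t)=\min_{\xi\in\mc{S}(\theta_j)}\tr(t\xi),\qquad n_j=\phi_j(1). \]
There are finitely many totally positive $\xi\in\mathfrak{a}$ of bounded trace, and each $a_i(\Omega,\xi)$ involves finitely many Hecke points. So $n_j\to\infty$.

\emph{Step 1: choice of a trace form.} The functions $\phi_j/n_j$ are concave and lie between $\min_\sigma t_\sigma$ and $\max_\sigma t_\sigma$. Along a subsequence they converge locally uniformly to a concave function $\phi$. Choose $t_0\in(1,2)^d$ at which $\phi$ is differentiable, and let $\epsilon>0$ be a small constant, to be chosen depending only on $\mathfrak{a}$. At all points of some neighborhood of $t_0$ in $(1,2)^d$, every supergradient of $\phi$ is within $\epsilon$ of $\nabla\phi(t_0)$ for the sup norm. Fix an auxiliary $\pi$ with $1/\pi=st_1$, where $t_1$ lies in this neighborhood and $0<s\leq1/4$. Put
\[ \mu_j=\phi_j(1/\pi)\geq sn_j. \]
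Passing to a subsequence, we may assume that this minimum is always attained on a slice of the same $\Lambda\in\mc{L}$.

\emph{Step 2: the leading terms.} Take $\theta=\theta_j$ with $j$ large. Let $m$ be the least value of the integer $\tr(\xi/\pi)+Q_K(\kappa)$ among the pairs $(\xi,\kappa)$ such that $a_i(\Lambda^\pi[\kappa],\xi)\neq0$ for some $i$. Let $\mc{T}$ be the finite set of such pairs attaining $m$.

We have $\pi^2\geq4$ at every real place. So Lemma \ref{lem.twist} gives $\mu_j\leq m\leq\mu_j+C$, with $C$ independent of $j$. It also shows that every $(\xi,\kappa)\in\mc{T}$ satisfies
\[ \xi\in\mc{S}(\theta_j),\qquad\tr(\xi/\pi)\leq\mu_j+C,\qquad Q_K(\kappa)\leq C. \]
Thus $\kappa$ lies in a finite set independent of $j$. Any limit point $v$ of the vectors $\xi/n_j$ satisfies $\tr(tv)\geq\phi(t)$ for all $t$, with equality at $t_1$. So $v$ is a supergradient of $\phi$ at $t_1$. For large $j$, the $\xi$ occurring in $\mc{T}$ therefore form a set of diameter at most $3\epsilon n_j$, and the $\xi/\pi$ form a set of diameter at most $6\epsilon sn_j\leq6\epsilon m$.

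\emph{Step 3: isolating one term.} Fix $(\xi_0,\kappa_0)\in\mc{T}$ and $i_0$ with $a_{i_0}(\Lambda^\pi[\kappa_0],\xi_0)\neq0$. If $(\xi,\kappa_0)\in\mc{T}$, then $(\xi-\xi_0)/\pi$ has trace zero. Since $\pi$ has degree one and $\xi-\xi_0$ is integral above $p$, this forces $(\xi-\xi_0)/\pi\in\mathfrak{a}$. Its coordinates in a fixed $\Z$-basis of $\mathfrak{a}$ are thus integers of size $O(\epsilon m)$, with an implied constant depending only on that basis.

Take a product of linear factors in these coordinates, times a polynomial in $\kappa$ of bounded degree. We obtain a polynomial $R(\xi,\kappa)$ that is non-zero at $(\xi_0,\kappa_0)$ and vanishes on the rest of $\mc{T}$. For $\epsilon$ small enough and $j$ large, $R(\nu(g),\kappa)\Psi_{i_0}(g)$ has degree at most $m$.

Next we choose a homogeneous harmonic polynomial $P_0$ of degree $6m$ on $B\oplus K$ that depends only on $(\nu(g),\kappa)$ and is non-zero at $(\xi_0,\kappa_0)$. If $\kappa_0\neq0$, we take $\langle\kappa,w\rangle^{6m}$, where $w\in K\otimes\Qb$ is isotropic and not orthogonal to $\kappa_0$. If $\kappa_0=0$, we take $\sum_ab_aQ_{1/\pi}^{3m-a}Q_K^a$ with $b_0=1$, where harmonicity determines the other $b_a$ recursively. Put $P=P_0R\Psi_{i_0}$. By \eqref{eq.average},
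\[ \zeta_m(\Lambda^\pi,P)=(P_0R)(\xi_0,\kappa_0)\,a_{i_0}(\Lambda^\pi[\kappa_0],\xi_0)\neq0. \]

\emph{Step 4: the contradiction.} By \S\ref{sss.harmonic}, on the quadric $Q=m$ the map $P$ is a sum of equivariant homogeneous harmonic maps $P'$ of degrees $r\in[5m,7m]$. For $j$ large these satisfy $3m<r\leq9m-5$, and $\theta_j$ kills all classes over the exceptional points of the right translates of $\Lambda^\pi$. If $r$ is odd, then $\zeta_m(\Lambda^\pi,P')=0$. If $r$ is even, Proposition \ref{prop.transfer} gives
\[ \zeta_m(\Lambda^\pi,P')=\sum_{k<m}c'_k\,\zeta_k(\Lambda^\pi,P'), \]
which vanishes by \eqref{eq.average} and the minimality of $m$. So $\zeta_m(\Lambda^\pi,P)=0$, contradicting Step 3.
\end{proof}

\section{Integrality of Hecke correspondences and Chow motives}\label{s.proofs}

In this section we deduce Theorems \ref{main.algebraic} and \ref{main.motive} from Theorem \ref{thm.finite}.

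\subsection{Proof of Theorem \ref{main.algebraic}}
For $\Gamma$ small enough, $W_{\Qb}$ has a finite \'etale cover $W'$ that is a disjoint union of copies of $W_\Gamma$. Composing with pullback and normalized pushforward gives an injective multiplicative linear map $\mc{A}(W)\to\mc{A}(W')$. So we may assume $W=W'$. We define $\mc{N}_y$ for a transcendental point $y$ of $Y$ as in \S\ref{sss.negligible}, using the Hecke points in all of the copies.

Let $a\in\mc{A}(W)$, and choose a transcendental point in each component of $Y$. By Theorem \ref{thm.finite}, there is a non-zero polynomial $R$ such that the restriction $b|_y$ of $b=R(a)$ lies in $\mc{N}_y$ at each chosen point $y$. Now $b$ and the Hecke curves are defined over $\Qb$, and homological triviality is preserved by $\mathrm{Aut}(\C/\Qb)$. This group is transitive on the transcendental points of each component. Hence $b|_y\in\mc{N}_y$ for every transcendental $y$.

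Fix such a $y$. If $x$ is a correspondence from $W_y$ to a fiber $W_{y'}$, then applying $b$ to its class in $\CH(W_y\times W)$ gives $b|_{y'}\circ x$. Hecke points are transcendental, and $b$ preserves the span of the classes of type (b) in \S\ref{sss.negligible}. By induction, $b^k|_y$ is a sum of classes of type (b) and of composites of $k$ homologically trivial correspondences between fibers over Hecke points. These fibers are isogenous, so they have isomorphic Chow motives. By \S\ref{sss.kimura}, the composites vanish for large $k$.

The chosen points are geometric generic points of $Y_{\Qb}$. Spreading out and using the localization sequence, we find a finite union $Z\subseteq W$ of fibers such that $b^k$ is supported on $(Z\times W)\cup(W\times Z)$. Thus $b^k$ factors through a sum of Tate twists of motives of abelian varieties. By \S\ref{sss.kimura} it is integral, and therefore so is $a$. \qed

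\subsection{Proof of Theorem \ref{main.motive}}
By our hypothesis and the Jacquet--Langlands correspondence, $f$ transfers to a quaternion algebra $B$ split at exactly one real place. Choose $Y$ of level small enough that this transfer has non-zero invariants. Let $w=\max_\sigma k_\sigma$, $n=w-2$, and $W=\mc{M}^n$. Because the weight is paritious, the representation
\[ \bigotimes_\sigma\Big(\Sym^{k_\sigma-2}S_\sigma\otimes{\det}^{(w-k_\sigma)/2}\Big) \]
is a summand of $D^{\otimes n}\otimes\Qb$, and so of $H_n$. Here $S_\sigma$ is the standard representation of $B_\sigma$. Let $\mathbb{L}$ be the corresponding local system in the relative cohomology of $W/Y$, and let $x\in\mc{R}$ be a projector onto this summand.

The projector $x$ commutes with $B^\times$, so its $\lambda$-adic realizations are Galois invariant. By Lemma \ref{lem.hodge}(2) and \S\ref{sss.spread}, it is induced by a relative correspondence on $W_\C$. Specializing to $\Qb$ and averaging over Galois conjugates, we obtain such a correspondence $e$ defined over $F$.

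The Hecke algebra acts semisimply on $H^*(Y_{\Qb},\mathbb{L})$. By \cite{Carayol}, the simple module attached to $f$ has a two-dimensional multiplicity space, which carries the Galois representation of $f$. Let $T$ be a Hecke operator that acts as a rank one projector on this module and as zero on the other simple constituents. Then $a=Te$ is defined over $F$, and it acts on the associated graded of the Leray filtration of $H^*(W_{\Qb})$ as a projector onto one copy of this Galois representation.

By Theorem \ref{main.algebraic}, $a$ is integral in the ring of Chow correspondences over $\Qb$, and hence over $F$. The algebra $\Qb[a]$ is therefore finite-dimensional. Let $e_f$ be the idempotent of its local factor at $a=1$. It is defined over $F$ and has coefficients in a number field. In cohomology it projects onto the generalized $1$-eigenspace of $a$. We take $M(f)=(W,e_f)$. \qed

\begin{thebibliography}{99}

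\bibitem{AK} Y. Andr\'e and B. Kahn, \emph{Nilpotence, radicaux et structures mono\"idales}, Rend. Sem. Mat. Univ. Padova \textbf{108} (2002), 107--291.

\bibitem{BR} D. Blasius and J. Rogawski, \emph{Motives for Hilbert modular forms}, Invent. Math. \textbf{114} (1993), 55--87.

\bibitem{Borcherds} R. Borcherds, \emph{Automorphic forms with singularities on Grassmannians}, Invent. Math. \textbf{132} (1998), 491--562.

\bibitem{BWR} J. H. Bruinier and M. Westerholt-Raum, \emph{Kudla's modularity conjecture and formal Fourier--Jacobi series}, Forum Math. Pi \textbf{3} (2015), e7.

\bibitem{Carayol} H. Carayol, \emph{Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'Ecole Norm. Sup. \textbf{19} (1986), 409--468.

\bibitem{Du} T. Du, \emph{Modularity of Heegner cycles and arithmetic inner products on Kuga--Sato varieties}, arXiv:2611.31153 (2026).

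\bibitem{Fulton} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem{vanGeemen} B. van Geemen, \emph{Real multiplication on K3 surfaces and Kuga--Satake varieties}, Michigan Math. J. \textbf{56} (2008), 375--399.

\bibitem{Givental} A. Givental, \emph{Equivariant Gromov--Witten invariants}, Internat. Math. Res. Notices (1996), 613--663.

\bibitem{Hecke} E. Hecke, \emph{Eine neue Art von Zetafunktionen und ihre Beziehungen zur Verteilung der Primzahlen, II}, Math. Z. \textbf{6} (1920), 11--51.

\bibitem{Huybrechts} D. Huybrechts, \emph{Lectures on K3 surfaces}, Cambridge University Press, 2016.

\bibitem{Jannsen} U. Jannsen, \emph{Motives, numerical equivalence, and semi-simplicity}, Invent. Math. \textbf{107} (1992), 447--452.

\bibitem{Kimura} S.-I. Kimura, \emph{Chow groups are finite dimensional, in some sense}, Math. Ann. \textbf{331} (2005), 173--201.

\bibitem{Lieberman} D. Lieberman, \emph{Numerical and homological equivalence of algebraic cycles on Hodge manifolds}, Amer. J. Math. \textbf{90} (1968), 366--374.

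\bibitem{Miranda} R. Miranda, \emph{The moduli of Weierstrass fibrations over $\PP^1$}, Math. Ann. \textbf{255} (1981), 379--394.

\bibitem{Mumford} D. Mumford, \emph{A note of Shimura's paper ``Discontinuous groups and abelian varieties''}, Math. Ann. \textbf{181} (1969), 345--351.

\bibitem{OpenAI} OpenAI, \emph{Algebraicity of Kuga--Satake correspondences for K3 surfaces}, preprint, October 2026, \url{https://github.com/openai/math}.

\bibitem{Saito} T. Saito, \emph{Hilbert modular forms and $p$-adic Hodge theory}, Compos. Math. \textbf{145} (2009), 1081--1113.

\bibitem{Schlickewei} U. Schlickewei, \emph{The Hodge conjecture for self-products of certain K3 surfaces}, J. Algebra \textbf{324} (2010), 507--529.

\bibitem{Scholl} A. J. Scholl, \emph{Motives for modular forms}, Invent. Math. \textbf{100} (1990), 419--430.

\bibitem{Wildeshaus} J. Wildeshaus, \emph{Chow motives without projectivity}, Compos. Math. \textbf{145} (2009), 1196--1226.

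\bibitem{Witten} E. Witten, \emph{Phases of $N=2$ theories in two dimensions}, Nuclear Phys. B \textbf{403} (1993), 159--222.

\bibitem{YZZ} X. Yuan, S.-W. Zhang, and W. Zhang, \emph{The Gross--Kohnen--Zagier theorem over totally real fields}, Compos. Math. \textbf{145} (2009), 1147--1162.

\end{thebibliography}

\end{document}
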